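\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\TT}{\mathtt T}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\medskip\par\noindent}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\Large On the validity of the Boltzmann equation\\[1mm] for inverse power law potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
ABSTRACT. We study classical particles which repel each other with the potential $|q|^{-s}$, $s>2$, without truncation and without noise. The low--density limit is taken in a periodic box which is much longer than it is wide. We prove that the distribution of velocities converges, for all times and for large data, to the solution of the spatially homogeneous nonlinear Boltzmann equation without angular cutoff. When the length of the box is comparable to the mean free path, we obtain the space--dependent linear equation for a tagged particle. Both results follow from the convergence of the Newtonian motion to a one--dimensional gas with random collisions. The limits are taken in succession, and no rate is obtained.

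\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The first derivation of the Boltzmann equation from the laws of mechanics is due to Lanford \cite{La75}, who treated hard spheres for a fraction of the mean free time. Smooth potentials with compact support were taken up by King \cite{Ki75}. The proof for them was completed by Gallagher, Saint--Raymond and Texier \cite{GST13} and by Pulvirenti, Saffirio and Simonella \cite{PSS14}. The restriction to short times has since been removed, on the lifespan of a regular solution, by Deng, Hani and Ma \cite{DHM24} for hard spheres and in \cite{OA26,DJW26} for short range potentials.

These theorems leave out the interaction with which Maxwell and Boltzmann worked, the inverse power law $\Phi(q)=|q|^{-s}$. The equation expected in that case is
\begin{equation}\label{BE}
(\pa_t+v\cdot\nabla_x)f=\int_{\R^3}dv_*\int B(p,dp')\,\big\{f(v')f(v_*')-f(v)f(v_*)\big\},
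\end{equation}
where
\begin{equation}\label{coll}
p=v-v_*,\qquad v'=\tfrac12(v+v_*+p'),\qquad v_*'=\tfrac12(v+v_*-p').
\end{equation}
Here $B(p,\cdot)$ is the image of the measure $|p|\,db$ on the plane $p^\perp$ under the map $b\mapsto p'$, and $p'$ is the final velocity of the solution of $\ddot q=-2\nabla\Phi(q)$ with incoming asymptote $b+\tau p$. The density of $B$ in the deflection angle $\vartheta$ is $|p|^\gamma$ times a function of $\vartheta$ which behaves as $\vartheta^{-1-2/s}$ at zero, with $\gamma=1-4/s$. Thus $B$ has infinite mass, while for $s>2$
\begin{equation}\label{Bmom}
\int B(p,dp')\,\vartheta=C|p|^{\gamma},\qquad \int B(p,dp')\,|p'-p|=C'|p|^{1+\gamma},\qquad 0<1+\gamma<2 .
\end{equation}
Whether \eqref{BE} follows from Newton's equations is the first question left open in the last section of \cite{PSS14}. Its linear version is raised in \cite{BGS16}.

There are two obstacles. First, the total cross--section is infinite, so that an expansion in the number of collisions does not converge absolutely on any time interval. Second, the tail of the potential cannot be dropped. If the mean free path is $\e^{-1}$, an encounter at distance $|b|$ displaces a particle by about $|b|^{-s}\e^{-1}$ before its next close collision. Encounters at distances as large as a negative power of $\e$ therefore decide which close collisions take place. Their strength varies continuously with $b$, and some of them are neither weak enough to be neglected nor strong enough to erase the memory of the past.

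The derivations in the literature concern linear equations, and they alter the potential. Desvillettes and Pulvirenti \cite{DP99} treat fixed scatterers with a truncated power law. Ayi \cite{Ay17} follows a tagged particle in an equilibrium gas, for a potential of infinite range which decays much faster than exponentially; see \cite{ET17} for an ideal background. Le Bihan \cite{LB26} obtains the linearized equation from truncated power laws.

In this paper we derive the nonlinear equation, in the spatially homogeneous case, from the exact potential $|q|^{-s}$. The result holds for every $s>2$ and for all times (Theorem \ref{thm:NL}). Each particle interacts with all the others and with all their periodic images, and the only randomness is that of independent initial data. We also derive the space--dependent linear equation (Theorem \ref{thm:L}).

We overcome the second obstacle by means of the shape of the box, which has one side much longer than the other two. A particle and its images then form a plane array. Far from the plane the force is still of long range, but it is perpendicular to the plane up to exponentially small terms. The fine structure of the array is felt only when two arrays meet, and the outcome depends on their relative transversal position, which we call the \emph{phase}. We prove that the successive phases become independent and uniform (Theorem \ref{thm:cross}). The scattering of one array by another cannot be computed, and it might be insensitive to some component of the phase. The point which makes the proof possible is a dichotomy (Lemma \ref{lem:rigid}): a displacement of the phase either changes the outgoing velocity, or is an exact symmetry of the scattering.

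This does not settle the question of \cite{PSS14} in full. The box is thin, the limits are taken one after the other, and the nonlinear equation is obtained only for homogeneous solutions.

The homogeneous equation has been obtained from stochastic particle systems since Kac \cite{Ka56}, and our last step is the usual compactness argument for those systems. One--dimensional gases with random collisions were studied by Caprino and Pulvirenti \cite{CP95}. The idea that rare encounters in a bounded container become random appears, for dispersing billiards, in \cite{DN16}. On a flat torus it fails in general, as the periodic Lorentz gas shows \cite{MS11}. Other borrowed tools are pointed out where they are used.

Section \ref{sec:hs} describes the mechanical system and the two--body problem, and Section \ref{sec:cp} the limiting stochastic gas. The results are stated in Section \ref{sec:res}. Sections \ref{sec:cs} and \ref{sec:flow} contain the estimates needed for the proofs, which are given in Section \ref{sec:proof}. The wave operators are constructed in the Appendix.

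%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The hamiltonian system}\label{sec:hs}

\begin{hyp}\label{hyp:pot}
The pair potential is $\Phi(q)=|q|^{-s}$, $q\in\R^3$, with $s>2$.
\end{hyp}

Let $\Gamma=L\Z\times R\Z^2$, with $L,R\ge1$. We write $q=(z,y)\in\R\times\R^2$, and call $z$ the longitudinal and $y$ the transversal component. The plane $\R^2$ is identified with $\{z=0\}$. The motion of $N$ particles of unit mass on $\R^3/\Gamma$ is governed by
\begin{equation}\label{Newton}
\frac{d^2q_i}{d\tau^2}=-\sum_{j\ne i}\sum_{n\in\Gamma}\nabla\Phi(q_i-q_j+n).
\end{equation}
The series converges absolutely because $s>2$. Its sum is the gradient of a periodic function which is bounded below and diverges on $\Gamma$, so the flow is global. A particle feels no net force from its own images. Hence the periodic extension of a solution obeys Newton's equations in $\R^3$.

\head{The Boltzmann--Grad scaling.}
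The small parameter is the density, and it fixes the macroscopic variables:
\begin{equation}\label{BG}
\e=\frac{N}{LR^2},\qquad X=\e q,\qquad t=\e\tau .
\end{equation}
In these variables the potential is $\Phi(X/\e)$, there are $\e^{-2}$ particles per unit volume, and the mean free path between close collisions is of order one. The box has length
\begin{equation}
\ell=\e L=N/R^2 .
\end{equation}
We regard $N$, $R$ and $\e$ as the independent parameters.

\subsection{Statistical description}

Put $x_i=\e z_i\in\R/\ell\Z$ and $\zeta=(x_i,v_i)_{i\le N}$, where $v_i\in\R^3$ is the velocity of particle $i$. Its longitudinal component is denoted by $v_i^\parallel$. Fix $\beta>0$ and set
\[
M(v)=\Big(\frac\beta{2\pi}\Big)^{3/2}e^{-\beta v^2/2},\qquad d\pi_N=\prod_{i=1}^N\frac{dx_i}{\ell}\,M(v_i)\,dv_i .
\]
We call an initial distribution \emph{admissible} if the law of $\zeta$ is independent of $\e$ and has a bounded density with respect to $\pi_N$, while the transversal positions are uniform, independent of each other and of $\zeta$. The supremum of this density is denoted by $C_0$. It may depend on $N$.

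The empirical distribution of the velocities at the macroscopic time $t$ is
\[
\mu^\e_t=\frac1N\sum_{i=1}^N\delta_{v_i(t)} .
\]
We metrize weak convergence by $d(\mu,\mu')=\sup\langle\mu-\mu',\varphi\rangle$, the supremum being over the $1$--Lipschitz functions with $|\varphi|\le1$.

\subsection{The two--body scattering}\label{sec:2b}

For two particles and $L=\infty$, the relative position $q=(z,y)$ and the relative velocity $p=(u,w)$ satisfy
\begin{equation}\label{2b}
\dot q=p,\qquad\dot p=-2\nabla W(q),\qquad W(q)=\sum_{n\in R\Z^2}\Phi(q+n).
\end{equation}
We let $q$ vary in $\R^3$, and denote the flow by $\TT_\tau$. Split $W=W_0+W_1$, where
\begin{equation}\label{W0}
W_0(z)=\frac{2\pi}{(s-2)R^2}\,|z|^{2-s}
\end{equation}
is the transversal average of $W$. This is the planar potential of channeling theory \cite{Li65}. The series defining $W$ is analytic and $O(R^{-s})$ for $|{\rm Re}\,z|\ge R$, $|{\rm Im}\,q|\le|{\rm Re}\,z|/2$. Shifting the contour in its Fourier coefficients with respect to $y$ gives
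\begin{equation}\label{W1}
|W_1(q)|\le CR^{-s}e^{-c|{\rm Re}\,z|/R}\qquad\text{for }|{\rm Re}\,z|\ge R,\quad|{\rm Im}\,q|\le|{\rm Re}\,z|/8 .
\end{equation}

The long range part $W_0$ can be removed by a change of variables. For $z,u\neq0$ put
\begin{equation}\label{bar}
\bar u={\rm sgn}(u)\sqrt{u^2+4W_0(z)},\qquad
\bar z={\rm sgn}(z)\int_{z_*}^{|z|}\Big(1-\frac{4W_0(r)}{\bar u^2}\Big)^{-1/2}dr,
\end{equation}
where $z_*>0$ solves $4W_0(z_*)=\bar u^2$. Let $J(q,p)=(\bar q,\bar p)=((\bar z,y),(\bar u,w))$. Since $d\bar z\wedge d\bar u=dz\wedge du$, the map $J$ is symplectic. It transforms the motion in the potential $W_0$ into free motion.

\begin{lem}\label{lem:wave}
There are injective, real analytic, symplectic maps $\Omega_\pm$, defined on the whole set $\{(q,p):u\ne0\}$, such that
\[
J\,\TT_\tau\,\Omega_\pm(q,p)-(q+\tau p,p)\longrightarrow0\qquad\text{as }\tau\to\pm\infty .
\]
The convergence is exponentially fast and locally uniform, together with all derivatives. The maps $\Omega_\pm$ conjugate the free flow to $\TT_\tau$ and commute with the translations by $R\Z^2$. Their ranges are open and of full measure. The derivatives of $J^{\pm1}$ grow at most polynomially as $|z|\to\infty$, locally uniformly in $\bar u\neq0$.
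\end{lem}

The proof is in the Appendix.

\head{The scattering map.}
The map
\[
S=\Omega_+^{-1}\Omega_-:\ (q,p)\mapsto(q',p')
\]
is analytic and symplectic on an open set of full measure. It commutes with the free flow and with the translations by $R\Z^2$, and $|p'|=|p|$. The \emph{phase} of $(q,p)$ is the point $\theta=y-wz/u$ at which the line $q+\tau p$ meets the plane $z=0$. The outgoing velocity is a function
\[
p'=P(\theta,p),
\]
periodic in $\theta$. Writing $q=\theta+\tau p$ we have $dq\,dp=|u|\,d\tau\,d\theta\,dp$. Therefore $S$ induces an almost everywhere invertible map of $(\R^2/R\Z^2)\times\R^3$ which preserves the flux $|u|\,d\theta\,dp$.

A point $(\theta,p)$ in the domain of $P$ is called \emph{regular} if the rank of $\pa_\theta P$ is constant near it. By analyticity almost every point is regular. We do not know whether the rank is always two there, and the next lemma makes this information unnecessary. The argument is modelled on the classical fact that the rulings of a complete developable surface are entire straight lines \cite{HN59}.

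\begin{lem}\label{lem:rigid}
Near a regular point, $D=\ker\pa_\theta P$ is a constant subspace of $\R^2$, spanned by vectors of $R\Z^2$. For every $\lambda\in D$, of any size, $(q+\lambda,p)$ is in the domain of $S$ and
\begin{equation}\label{rigid}
S(q+\lambda,p)=(q'+\lambda,p'),\qquad\lambda\cdot dp'=\lambda\cdot dp .
\end{equation}
\end{lem}

{\em Proof.} Since $p'$ is constant along the free flow, the map $(q,p)\mapsto(p,p')$ has constant rank $3+r$ near the given point, where $r$ is the rank of $\pa_\theta P$. Locally its image is a manifold $\mathcal M\subset\R^6$ of dimension $3+r$, and its fibres are connected and of dimension $3-r$. As $S$ is symplectic, $q\cdot dp-q'\cdot dp'=dG$ locally. This form vanishes on the fibres, so $G$ is a function on $\mathcal M$. Hence the fibre over $(p,p')$, regarded as a set of pairs $(q,q')$, lies in the affine space
\[
\mathcal F=\big\{(q,q'):\ q\cdot\delta p-q'\cdot\delta p'=dG(\delta p,\delta p')\ \text{ for all }(\delta p,\delta p')\in T_{(p,p')}\mathcal M\big\}.
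\]
This space has dimension $3-r$ too, so the fibre is open in it. The maps $\Omega_-(q,p)$ and $\Omega_+(q',p')$ are analytic on all of $\mathcal F$ and agree on the fibre. They therefore agree on $\mathcal F$.

Each $\lambda\in D$ gives a vector $(\lambda,\lambda')$ tangent to the fibre, with $\lambda'$ linear in $\lambda$. We have shown that
\[
S(q+\lambda,p)=(q'+\lambda',p'),\qquad\lambda'\cdot dp'=\lambda\cdot dp .
\]
In particular $P(\cdot,p)$ is constant on $\theta+D+R\Z^2$. If $D$ were a line of irrational slope, this set would be dense and $\pa_\theta P$ would vanish, a contradiction. So $D$ is spanned by lattice vectors. There are countably many such subspaces and $D$ depends continuously on the point, hence it is locally constant. Finally $\lambda'=\lambda$ for lattice vectors, because $S$ commutes with lattice translations. By linearity the same holds on $D$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
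\section{The crossing process}\label{sec:cp}

We now introduce the stochastic gas which describes \eqref{Newton} when $\e\to0$ with $N$ and $R$ fixed.

\begin{defi}
In the crossing process the state $\zeta=(x_i,v_i)_{i\le N}$ moves freely, $\dot x_i=v_i^\parallel$, until $x_i=x_j$ for some $i<j$. This event is called a crossing. At a crossing $p=v_i-v_j$ is replaced by $P(\theta,p)$, while $v_i+v_j$ is kept fixed. The phases $\theta$ are independent and uniform on $\R^2/R\Z^2$.
\end{defi}

We speak of a crossing also when the two particles are sent back. Let $\pi_{ij}$ be the measure $\pi_N$ conditioned on $x_i=x_j$, and put $u=v_i^\parallel-v_j^\parallel$.

\begin{prop}\label{prop:dom}
For an admissible initial distribution the process is almost surely defined for all times. It has finitely many crossings in bounded intervals, no two of them simultaneous. At each time its density with respect to $\pi_N$ is at most $C_0$. For $h\ge0$,
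\begin{equation}\label{dom}
\E\sum h(\zeta^-)\le C_0\,\frac T\ell\int|u|\,h\,d\pi_{ij},
\end{equation}
where the sum is over the crossings of $i$ and $j$ in $[0,T]$ and $\zeta^-$ is the incoming state.
\end{prop}

{\em Proof.} Give the space--time surface $\bigcup_{i<j}\{x_i=x_j\}$ the flux measure $\ell^{-1}|u|\,dt\,d\pi_{ij}$. Let $a_m$ and $b_m$ be the densities, with respect to it, of the time and the state just before and just after the $m$--th crossing. Suppose that they exist for $m\le k$ and that $b_1+\dots+b_k\le C_0$, which is trivially so for $k=0$.

Almost every point of the surface is reached by a free flight either from time zero or from one earlier point of the surface, and densities are constant along free flights. Hence $a_1+\dots+a_{k+1}\le C_0$. The random scattering preserves the flux measure, by Section \ref{sec:2b} and conservation of energy, so $b_1+\dots+b_{k+1}\le C_0$. This proves \eqref{dom}. Simultaneous crossings and undefined scatterings have zero flux, and the total flux is finite. Following one more free flight gives the bound at a fixed time. \qed

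%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Assumptions and results}\label{sec:res}

Hypothesis \ref{hyp:pot} is in force throughout. For the nonlinear equation we assume:

\begin{hyp}\label{hyp:NL}
At time zero the particles are independent. Their positions are uniform and their velocities have a probability density $f_0$ with $\sup_v e^{\beta v^2/2}f_0(v)<\infty$.
\end{hyp}

For a bounded Lipschitz function $\varphi$ put
\[
\Delta\varphi=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*),\qquad \cA\varphi(v,v_*)=\int B(p,dp')\,\Delta\varphi .
\]
By \eqref{Bmom} the function $\cA\varphi$ is continuous, and $|\cA\varphi|\le C\,{\rm Lip}(\varphi)|p|^{1+\gamma}$. A \emph{weak solution} of the homogeneous equation \eqref{BE} is a family of probability measures $f_t$, with constant momentum and energy, such that for all these $\varphi$
\begin{equation}\label{weak}
\langle f_t,\varphi\rangle=\langle f_0,\varphi\rangle+\frac12\int_0^t\langle f_r\otimes f_r,\cA\varphi\rangle\,dr .
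\end{equation}

We use one result from the theory of this equation: \emph{if $f_0$ satisfies Hypothesis \ref{hyp:NL}, there is exactly one weak solution on any interval $[0,T]$.} For $s=4$ finite energy suffices \cite{TV99}. For $s>4$ an exponential moment suffices \cite{FM09}. For $2<s<4$ finite entropy and enough moments suffice \cite{Xu18}.

\begin{thm}\label{thm:NL}
Assume Hypotheses \ref{hyp:pot} and \ref{hyp:NL}, and let $f_t$ be the weak solution with datum $f_0$. Then for every $T>0$ the Newtonian dynamics \eqref{Newton} satisfies
\[
\lim_{N\to\infty}\ \limsup_{R\to\infty}\ \limsup_{\e\to0}\ \E\sup_{0\le t\le T}d(\mu^\e_t,f_t)=0 .
\]
\end{thm}

Consequently there are thresholds $R_0(N)$ and $\e_0(N,R)$ such that the convergence holds, for all $T$, along every sequence with $N\to\infty$, $R\ge R_0$ and $\e\le\e_0$. By symmetry chaos propagates: the law of $(v_1(t),\dots,v_j(t))$ tends weakly to $f_t^{\otimes j}$ for all $j$ and $t$.

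In Theorem \ref{thm:NL} the length $\ell$ tends to zero. For a tagged particle it can be kept fixed.

\begin{hyp}\label{hyp:L}
The length $\ell>0$ is fixed, so that $R^2=N/\ell$. The initial distribution is admissible, and its density with respect to $\pi_N$ is a function $h_0(x_1,v_1)$ independent of $N$.
\end{hyp}

\begin{thm}\label{thm:L}
Assume Hypotheses \ref{hyp:pot} and \ref{hyp:L}. As $\e\to0$ the law of $(x_1(t),v_1(t))$ converges weakly to a density $g^N_t\le C_0M/\ell$. As $N\to\infty$ the family $g^N$ is relatively compact for weak convergence, locally uniformly in $t$. Every limit point $g$ has initial value $h_0M/\ell$ and solves the linear Boltzmann equation: for $\varphi\in C^1_c((\R/\ell\Z)\times\R^3)$,
\begin{equation}\label{lin}
\frac d{dt}\langle g_t,\varphi\rangle=\Big\langle g_t,\ v^\parallel\pa_x\varphi+\int dv_*\,M(v_*)\int B(p,dp')\big[\varphi(x,v')-\varphi(x,v)\big]\Big\rangle .
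\end{equation}
\end{thm}

Both statements rest on the following one, which needs no relation between $N$ and $R$ and no homogeneity.

\begin{thm}\label{thm:cross}
Fix $N$, $R$, an admissible initial distribution and $T,\delta>0$. For all sufficiently small $\e$, the Newtonian motion $(x_i^\e,v_i^\e)$ and the crossing process $(x_i,v_i)$ can be coupled so that, with probability at least $1-\delta$,
\[
|x_i^\e(t)-x_i(t)|+|v_i^\e(t)-v_i(t)|\le\delta
\]
for every $i$ and every $t\le T$ at distance greater than $\delta$ from the crossing times of particle $i$.
\end{thm}

\subsection{General strategy of the proof}

The argument has three parts.

-- We prescribe the phases, and force the Newtonian motion to realize them by moving one particle sideways before each crossing (Section \ref{sec:flow}). The result is a true trajectory when all these displacements are periods of the box.

-- In macroscopic units the periods form a lattice of mesh $\e R$, and the displacements converge to a submersion. The probability of a set of phases is therefore a Riemann sum. Its limit is the probability in the crossing process (Section \ref{sec:pf3}).

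-- For large $R$ the cross--section of an array tends to that of a single particle (Section \ref{sec:cs}). Sums over crossings can then be replaced by time integrals, and the kinetic equations follow (Sections \ref{sec:count}--\ref{sec:pf2}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cross--section of an array}\label{sec:cs}

In this section we write $P_R$ for $P$. Let $B_R(p,\cdot)$ be the image under $P_R(\cdot,p)$ of the measure $|u|\,d\theta$ on a square of side $R$. The law of $p'$ at a crossing is then $B_R(p,\cdot)/(|u|R^2)$.

\begin{prop}\label{prop:cs}
As $R\to\infty$,
\[
\int dp\,e^{-\beta p^2/4}\sup_{{\rm Lip}(\psi)\le1}\Big|\int(B_R-B)(p,dp')\big[\psi(p')-\psi(p)\big]\Big|\longrightarrow0 .
\]
Moreover $\int dp\,e^{-\beta p^2/4}\int B_R(p,dp')|p'-p|$ is bounded uniformly in $R$.
\end{prop}

{\em Proof.} Let $P_\infty(\theta,p)$ be the final velocity of the orbit in the single potential $\Phi$ with incoming asymptote $\theta+\tau p$. The projection of the plane $z=0$ on $p^\perp$ has Jacobian $|u|/|p|$. So $B(p,\cdot)$ is the image under $P_\infty(\cdot,p)$ of $|u|\,d\theta$ on $\R^2$.

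\smallskip
\emph{Pointwise convergence.} Fix $(\theta,p)$ such that neither $p$ nor $P_\infty(\theta,p)$ is parallel to the plane. This excludes a null set. On the incoming branch with $|z|\ge R$, take $z$ as the independent variable. By \eqref{W1}, the variables $\bar u$ and $w$ differ from their limits by $O(R^{-s}e^{-c|z|/R})$. Integrating $dy/dz=w/u$, we find that at $|z|=R$ the orbit is within $O(R^{1-s})$ of the orbit in the potential $W_0$ to which it is asymptotic. Its velocity there is $p+O(R^{-s})$.

The orbits in $W_0$ with different phases are translates of each other. We may thus shift the origin of $\theta$, by an amount depending only on $p$ and $R$, so that the orbit reaches $|z|=R$ within $O(R^{1-s})$ of the line $\theta+\tau p$. The shift does not change $B_R$.

In a cone $|z|\ge c|q|$, and in a fixed ball, the terms $n\ne0$ in \eqref{2b} exert a total force $O(R^{-2}(R+|z|)^{1-s})$. The term $n=0$ exerts a force $O(|q|^{-s-1})$. For large $r$ the orbit therefore stays in such a cone until it reaches $|q|=r$. It arrives there within $O(r^{1-s}+R^{1-s})$ of the line, with velocity $p+O(r^{-s}+R^{-s})$. Every limit of these orbits as $R\to\infty$ is consequently the orbit in $\Phi$ with asymptote $\theta+\tau p$, and the convergence is uniform on bounded time intervals. On the way out the orbit stays in a cone around $P_\infty$, where it receives an impulse $O(r^{-s}+R^{-s})$ beyond $|q|=r$. Hence $P_R\to P_\infty$ almost everywhere.

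\smallskip
\emph{Domination.} Let $I_R(\theta,p)=2\int|\nabla W|\,d\tau$, the integral being along the whole orbit, and define $I_\infty$ in the same way from $\Phi$. Outside the square of side $R$ centred at the origin, redefine $I_R=0$ and $P_R=p$. Then $|P_R-p|\le I_R$, and $\liminf I_R\ge I_\infty$ almost everywhere by the first step. Put $dm=e^{-\beta p^2/4}|u|\,d\theta\,dp$. Conservation of volume and energy gives
\[
\int I_R\,dm=2\int_{\R^3/R\Z^2}dq\int dp\,|\nabla W|\,e^{-\beta p^2/4-\beta W}
\le2\int_{\R^3}dq\int dp\,|\nabla\Phi|\,e^{-\beta p^2/4-\beta\Phi}=\int I_\infty\,dm .
\]
Here we used $W(q)\ge\Phi(q+n)$ for each $n$. The last integral is finite because $s>2$, which proves the uniform bound. By Scheff\'e's lemma $I_R\to I_\infty$ in $L^1(m)$. Since $|P_R-P_\infty|\le I_R+I_\infty$, we conclude that $\int|P_R-P_\infty|\,dm\to0$. This implies the first assertion. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
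\section{Flows with prescribed phases}\label{sec:flow}

In this section $N$, $R$ and $T$ are fixed, and $\zeta$ denotes the initial state. We condition on the initial transversal positions $y_i\in[0,R)^2$ and lift all trajectories to $\R^3$.

A \emph{history} of the crossing process is a list $(\zeta,\theta_1,\dots,\theta_n)$, where $n$ is the number of crossings in $[0,T]$ and $\theta_m$ are their phases. It is \emph{regular} if the crossing times $t_m$ are distinct and lie in $(0,T)$, and each $(\theta_m,p_m)$ is a regular point, $p_m$ being the incoming relative velocity. By Proposition \ref{prop:dom} almost every history is regular.

Fix a regular history, and let $D_m$ be the subspace given by Lemma \ref{lem:rigid} at its $m$--th crossing. Complete a basis of $D_m\cap R\Z^2$ to a basis of $R\Z^2$. Let $E_m$ be the space spanned by the added vectors, and $\Pi_m$ the projection on $E_m$ along $D_m$. Put
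\[
E=\prod_{m=1}^nE_m,\qquad\Lambda=\prod_{m=1}^n(E_m\cap R\Z^2).
\]
We normalize the Lebesgue measure $d\sigma$ on $E$ so that $\Lambda$ has covolume one.

Let $U$ be a small ball in the variables $(\zeta,\sigma)$, $\sigma\in E$, centred at the values $\zeta$ and $\sigma_m=\Pi_m\theta_m$ of the fixed history. The \emph{chart} $\hat U$ is the set of the histories with $(\zeta,(\Pi_m\theta_m)_m)\in U$ modulo $\Lambda$. By \eqref{rigid}, on $\hat U$ the path of the process depends only on $(\zeta,\sigma)$. The probability of $\hat U$ is $\int_UF_0(\zeta)\,d\zeta\,d\sigma$, where $F_0$ is the Lebesgue density of $\zeta$. We shrink $U$ freely in what follows.

\subsection{The limit flow}

For $(\zeta,\sigma)\in U$, attach to the particles of the crossing process positions $X_i\in\R^3$, with $X_i(0)=(x_i,0)$ and $\dot X_i=v_i$. At the $m$--th crossing, of the pair $i<j$, let $\Theta_m$ be the transversal component of $X_i-X_j$. Set
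\[
Y_m=\Pi_m\Theta_m
\]
and replace $X_i$ by $X_i-Y_m$. The new relative velocity is $P(\sigma_m,p_m)$. This defines a smooth map $Y=(Y_m)_m:U\to E$.

\begin{lem}\label{lem:sub}
$Y$ is a submersion.
\end{lem}

{\em Proof.} Keep the initial positions fixed. The map $(v(0),\sigma)\mapsto(X(T),Y)$ acts between spaces of equal dimension, so it is enough to show that its differential is injective. Take a variation with $\delta X(T)=0$ and $\delta Y=0$. As for dispersing billiards \cite{Si70}, consider
\[
Q(t)=\sum_i\delta X_i(t)\cdot\delta v_i(t).
\]
Between crossings $\dot Q=\sum_i|\delta v_i|^2$.

At the $m$--th crossing, the variations of the other particles and of the centre of mass of the pair are continuous. The rest of $Q$ is $\frac12\delta X\cdot\delta p$, where $X=X_i-X_j$. Since $\delta Y_m=0$, the vector $\lambda=\delta\Theta_m$ belongs to $D_m$. The values of $\delta X$ before and after the crossing are $\lambda-p\,\delta t_m$ and $\lambda-p'\delta t_m$. Now $\lambda\cdot\delta p=\lambda\cdot\delta p'$ by \eqref{rigid}, and $p\cdot\delta p=p'\cdot\delta p'$ by conservation of energy. So $Q$ is continuous.

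As $Q(0)=Q(T)=0$, all the $\delta v_i$ vanish at all times. In particular $\pa_\theta P\,\delta\sigma_m=0$, whence $\delta\sigma_m\in D_m\cap E_m=\{0\}$. \qed

\subsection{The corrected Newtonian flow}

Put $Z=(\log\e)^2$. We say that a pair $i<j$ \emph{enters} when its longitudinal distance modulo $L$ decreases to $Z$. Let $(q,p)$ be its relative state at that moment, with $z$ reduced to $\pm Z$. The phase of the entrance is by definition the phase of $J(q,p)$, that is $y-w\bar z/\bar u\in\R^2$.

For $(\zeta,\sigma)\in U$ we solve \eqref{Newton} with the following correction. At the $m$--th entrance, with phase $\theta_m^\e$, set
\begin{equation}\label{Yeps}
Y^\e_m=\e\,(\Pi_m\theta^\e_m-\sigma_m)
\end{equation}
and replace $X_i=\e q_i$ by $X_i-Y_m^\e$. After the correction the phase belongs to $\sigma_m+D_m$.

\begin{lem}\label{lem:C1}
For small $\e$ the corrected flow has exactly $n$ entrances in $[0,T]$, by the same pairs as in the limit flow. Their times converge to the crossing times. The position and velocity of each particle converge to those of the limit flow, uniformly on $U$ and away from the crossing times of that particle. Moreover $Y^\e\to Y$ in $C^1(U)$.
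\end{lem}

{\em Proof.} Choose fixed times $0=r_0<t_1<r_1<\dots<t_n<r_n=T$. Consider the map which takes the macroscopic state $(X,v)$ at time $r_{m-1}$, and $\sigma_m$, to the state at time $r_m$ and $Y_m^\e$. It suffices to prove that it converges in $C^1$ near the values of the fixed history. The lemma then follows by composition.

\smallskip
\emph{The far field.} The force exerted on particle $k$ by particle $l$ and its images is $-\sum_{h\in\Z}\nabla W(q_k-q_l+(hL,0))$. On $[r_{m-1},r_m]$ all these terms have $|z|\ge c/\e$, except one which belongs to the crossing pair. By \eqref{W0} and \eqref{W1}, the sum of the others is $\e^{s-1}$ times a smooth function of $(x_1,\dots,x_N)$, up to exponentially small terms. This far field is $O(\e^{s-1})$ in $C^1$ in microscopic variables. In macroscopic variables it gives an acceleration which is $O(\e^{s-2})$ in $C^1$. This settles in particular the case $n=0$.

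\smallskip
\emph{Before the entrance.} Take the macroscopic distance $x=\e z$ of the pair as the independent variable, and use $\bar u$ in place of $u$. The force due to $W_0$ then disappears from the equations. The function $W_0$ enters only through
\[
u={\rm sgn}(\bar u)\sqrt{\bar u^2-4W_0(x/\e)},\qquad 0\le W_0(x/\e)\le CZ^{2-s}.
\]
The acceleration due to $W_1$ is $O(\e^{-2}e^{-cZ})$ in $C^1$. Hence the right hand sides, and their derivatives in the dependent variables, converge to those of free motion uniformly for $|x|\ge\e Z$. The initial value of $x$ is bounded away from zero, and near it the derivatives in $x$ converge too.

So the time of entrance and the macroscopic state at that time converge in $C^1$ to the incoming data of the limit crossing. At $|z|=Z$ the function $\bar z$ and its derivative in $\bar u$ are $O(Z^C)$. Therefore $\e\theta_m^\e\to\Theta_m$ and $Y_m^\e\to Y_m$ in $C^1$.

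\smallskip
\emph{The region $|z|\le Z$.} Here we use microscopic variables. After the correction the phase is $\sigma_m+\lambda$, with $\lambda\in D_m$ possibly of size $1/\e$. Since $D_m$ is spanned by periods, the points $(\sigma_m+\lambda,\bar p)$ stay in a compact subset of the domain of $S$, modulo $R\Z^2$.

Put the origin of time at the moment when the free line issued from $J(q,p)$ meets the plane, and set
\[
\alpha(\tau)=(\TT_\tau\Omega_-)^{-1}(q(\tau),p(\tau)).
\]
By Lemma \ref{lem:wave}, at the entrance $\alpha=(\sigma_m+\lambda,\bar p)+O(e^{-cZ})$ in $C^1$. The same lemma and the identity $\Omega_-=\Omega_+S$ show that, near our compact set, the first and second derivatives of $\TT_\tau\Omega_-$ are $O((1+|\tau|)^C)$ for both signs of $\tau$. The same holds for the inverse, the map being symplectic.

Without the far field $\alpha$ would be constant. With it, $\alpha$ varies by $O(\e^{s-1}Z^C)$ in $C^1$ during a time $O(Z)$. The other particles and the centre of mass of the pair move freely, up to errors of the same size. After a time $O(Z)$ the pair leaves the region transversally, and there $J(q,p)$ is the free evolution of $S(\alpha)$ up to $O(e^{-cZ})$ in $C^1$. By \eqref{rigid} we obtain, with errors $O(\e^{s-1}Z^C)$ in $C^1$:

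(i) at the exit $\bar p$ has been replaced by $P(\sigma_m,\bar p)$, while the momentum of the pair and the other velocities are unchanged;

(ii) the elapsed time and the displacements of all the particles are functions of $\sigma_m$ and of the velocities alone, with $C^1$ norm $O(Z^C)$.

\noindent The main terms do not depend on $\lambda$ or on any other position. On passing to macroscopic variables, derivatives in the positions are multiplied by $1/\e$, and the errors become $O(\e^{s-2}Z^C)$. They tend to zero because $s>2$. The quantities in (ii) are multiplied by $\e$ and tend to zero as well. So the passage from entrance to exit converges in $C^1$ to the instantaneous scattering.

\smallskip
\emph{After the exit.} The outgoing longitudinal relative velocity is not zero. The argument used before the entrance therefore applies up to time $r_m$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
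\section{Proof of the results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:cross}}\label{sec:pf3}

As in Gallavotti's treatment of the Lorentz gas \cite{Ga72}, we bound from below the probability of the good trajectories. Normalization then takes care of all the others.

Fix a chart, and suppose that $(\zeta,\sigma)\in U$ satisfies
\begin{equation}\label{lattice}
Y^\e(\zeta,\sigma)\in\e\Lambda .
\end{equation}
Then all the corrections are periods of the box, and on the torus the corrected flow is the true trajectory issued from $\zeta$. Its entrance phases form, together with $\zeta$, a history in $\hat U$. They determine $\sigma$ modulo $\Lambda$. So for each $\zeta$ there is at most one $\sigma=\sigma^\e(\zeta)$ with $(\zeta,\sigma)\in U$ satisfying \eqref{lattice}. Let $G^\e(U)$ be the set of the $\zeta$ for which there is one. We claim that, for $\psi\in C_c(U)$,
\begin{equation}\label{Riemann}
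\lim_{\e\to0}\int_{G^\e(U)}\psi(\zeta,\sigma^\e(\zeta))\,d\zeta=\int_U\psi\,d\zeta\,d\sigma .
\end{equation}

In \eqref{Yeps} the phase $\theta_m^\e$ depends only on $\zeta,\sigma_1,\dots,\sigma_{m-1}$. The map $(\zeta,\sigma)\mapsto(\zeta,Y^\e/\e)$ is thus triangular and injective, with Jacobian of modulus one. Let $\varrho^\e$ be the continuous density of the image of $\psi\,d\zeta\,d\sigma$ under $Y^\e$. For $k\in\Lambda$, the $\zeta$ with $Y^\e=\e k$ contribute $\e^{\dim E}\varrho^\e(\e k)$ to the integral on the left of \eqref{Riemann}. That integral equals
\[
\sum_{k\in\Lambda}\e^{\dim E}\varrho^\e(\e k).
\]

By Lemma \ref{lem:sub}, we may complete $Y$ by linear functions to a system of coordinates near $\overline U$. By Lemma \ref{lem:C1}, the same functions complete $Y^\e$ to systems of coordinates which converge in $C^1$. The formula for a change of variables shows that the $\varrho^\e$ are supported in a fixed compact set. It also shows that they converge uniformly to the continuous density $\varrho$ of the image under $Y$. The Riemann sums therefore tend to $\int\varrho=\int\psi$, which proves \eqref{Riemann}.

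Approximating $F_0$ in $L^1$ by continuous functions, we may insert the factor $F_0(\zeta)$ on both sides of \eqref{Riemann}. Hence for every open $U'\subset U$,
\begin{equation}\label{lower}
\liminf_{\e\to0}\,{\rm Prob}\,(G^\e(U'))\ge{\rm Prob}\,(\hat U').
\end{equation}
By Fatou's lemma this remains true after averaging over the initial transversal positions.

Now cover the regular histories by countably many charts $\hat U_k$, each with closure inside a larger chart. Take them so small that, within one chart, the crossing times, the positions and the velocities between corresponding crossings vary by less than $\delta/4$. Two charts which meet have the same subspaces $D_m=\ker\pa_\theta P$. Therefore, on removing from $\hat U_k$ the closures of the preceding charts, we get a set $\hat U_k'$ with $U_k'\subset U_k$ open. These sets are disjoint, and finitely many of them have total probability greater than $1-\delta/2$.

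The corresponding events $G^\e(U_k')$ are disjoint too, since the true trajectory determines its list of entrance phases. By \eqref{lower}, for small $\e$ there is a coupling under which $G^\e(U_k')$ and $\hat U_k'$ occur with the same index $k$, with probability at least $1-\delta$. On this event Lemma \ref{lem:C1} gives the required estimate. \qed

\subsection{Sums over crossings}\label{sec:count}

From now on we work with the crossing process. For a function $g(x,v,v_*)$ put
\[
\Sigma^t_{ij}[g]=\ell\sum\frac{g(x_i,v_i,v_j)}{|u|},\qquad
\|g\|=\iint\sup_x|g|\;M(v)M(v_*)\,dv\,dv_* .
\]
The sum is over the crossings of $i$ and $j$ in $[0,t]$, with the incoming velocities. By Propositions \ref{prop:dom} and \ref{prop:cs}, and since $\ell R^2=N$,
\begin{equation}\label{apriori}
\E\,\Sigma^T_{ij}[|g|]\le C_0T\|g\|,\qquad\E\sum|p'-p|\le\frac{CC_0T}N ,
\end{equation}
where the second sum is also over the crossings of one pair in $[0,T]$. The proof of the next lemma uses a functional of the type introduced by Bony \cite{Bo87}.

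\begin{lem}\label{lem:av}
Let $g$ be $C^1$ with compact support in $\{v^\parallel\ne v_*^\parallel\}$, and let $0<\rho\le\ell$. Put
\[
\mathcal E(t)=\Sigma^t_{ij}[g]-\int_0^t\frac\ell\rho\,\one\{x_i-x_j\in(0,\rho)\}\,g(x_i,v_i,v_j)\,dr .
\]
Then, with $C$ depending only on $s,\beta,T$ and on the support and the $C^1$ norm of $g$,
\[
\E\sup_{t\le T}|\mathcal E(t)|\le CC_0\,\ell,\qquad\sup_{t\le T}\E|\mathcal E(t)|\le CC_0\,(\rho+\ell/N).
\]
\end{lem}

{\em Proof.} Let $\chi$ be the $\ell$--periodic function equal to $x/\rho-1$ on $(0,\rho)$ and to zero on $[\rho,\ell]$. We follow $H=\chi(x_i-x_j)\,g/u$ along the process.

In free motion $\dot H=\rho^{-1}\one\{x_i-x_j\in(0,\rho)\}\,g+O(|\chi|)$. Just before a crossing of $i$ and $j$ we have $H=\one\{u<0\}\,g/|u|$. Just after it $H=-\one\{u>0\}\,g/|u|$, evaluated at the outgoing velocities. Both expressions are Lipschitz in the velocities, so the jump is $-g/|u|+O(|p'-p|)$. A crossing of $i$ or $j$ with a third particle changes $H$ by $O(|\chi|\,|p'-p|)$, where $p,p'$ refer to that crossing. Writing $\chi_t=\chi(x_i(t)-x_j(t))$, we obtain
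\[
|\mathcal E(t)|\le C\ell\Big(|\chi_0|+|\chi_t|+\int_0^t|\chi_r|\,dr+\sum_{\text{pair }ij}|p'-p|+\sum_{\text{pairs }ik,\,jk}|\chi|\,|p'-p|\Big).
\]
The first bound follows from $|\chi|\le1$ and \eqref{apriori}. For the second, note that $|\chi(x_i-x_j)|$ has mean at most $\rho/\ell$ under $\pi_N$, $\pi_{ik}$ and $\pi_{jk}$, and is independent of the velocities. Then apply Proposition \ref{prop:dom}. \qed

\subsection{Proof of Theorem \ref{thm:NL}}

Let $\mu_t$ be the empirical distribution of the velocities in the crossing process. For fixed $N$ and $R$ the crossing times are distinct. So in Theorem \ref{thm:cross} at most two particles are excepted at any time, with probability tending to one as $\delta\to0$. It follows that
\begin{equation}\label{red}
\limsup_{\e\to0}\E\sup_{t\le T}d(\mu^\e_t,f_t)\le\E\sup_{t\le T}d(\mu_t,f_t)+\frac4N .
\end{equation}

\head{The limit $R\to\infty$.}
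Keep $N$ fixed. Then $C_0$ is fixed and $\ell\to0$. Suppose that $g_R$ and $g$ do not depend on $x$, that $\|g\|<\infty$ and that $\|g_R-g\|\to0$. Then
\begin{equation}\label{aver}
\lim_{R\to\infty}\E\sup_{t\le T}\Big|\Sigma^t_{ij}[g_R]-\int_0^tg(v_i,v_j)\,dr\Big|=0 .
\end{equation}
Indeed, by \eqref{apriori} and Proposition \ref{prop:dom} we may replace $g_R$ and $g$ by one function as in Lemma \ref{lem:av}, with an arbitrarily small error. We then apply that lemma with $\rho=\ell$.

Let $\varphi\in C^1_c(\R^3)$, and define $\cA_R\varphi$ as $\cA\varphi$, with $B_R$ in place of $B$. At a crossing, the conditional mean of $\Delta\varphi$ is $\cA_R\varphi/(|u|R^2)$. Hence
\[
\langle\mu_t-\mu_0,\varphi\rangle=\frac1{N^2}\sum_{i<j}\Sigma^t_{ij}[\cA_R\varphi]+\mathcal N_t,
\]
where $\mathcal N$ is a martingale. Since $(\Delta\varphi)^2\le C|p'-p|$, Doob's inequality gives
\[
\E\sup_{t\le T}\mathcal N_t^2\le\frac C{N^3}\sum_{i<j}\E\,\Sigma^T_{ij}\Big[\int B_R(p,dp')|p'-p|\Big].
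\]
By Proposition \ref{prop:cs} we can use \eqref{aver} in both formulas. By \eqref{Bmom} and conservation of energy, the upper limit of the last expression is at most $C/N$, with $C$ independent of $N$. Thus
\begin{equation}\label{defect}
\limsup_{R\to\infty}\E\,\mathcal D_\varphi\le\frac{C_\varphi}{\sqrt N},\qquad
\mathcal D_\varphi=\sup_{t\le T}\Big|\langle\mu_t-\mu_0,\varphi\rangle-\frac12\int_0^t\langle\mu_r\otimes\mu_r,\cA\varphi\rangle\,dr\Big| .
\end{equation}

\head{The limit $N\to\infty$.}
Suppose that the theorem is false. By \eqref{red} and \eqref{defect} there are $\delta>0$ and a sequence of values of $(N,R)$, with $N\to\infty$, having two properties. The event $\sup_td(\mu_t,f_t)>\delta$ has probability at least $\delta$. Moreover $\mathcal D_\varphi\to0$ in probability for all $\varphi$ in a countable subset of $C^1_c$, dense for the $C^1$ norm. By the law of large numbers, $\mu_0$ and its energy converge in probability to $f_0$ and its energy. We can therefore select a sequence of deterministic paths for which all these convergences hold and $\sup_td(\mu_t,f_t)>\delta$.

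These paths have bounded energy, and $|\cA\varphi|\le C|p|^{1+\gamma}$ with $1+\gamma<2$. They are thus tight and asymptotically equicontinuous, and a subsequence converges uniformly to a path $\tilde f_t$. The same bound lets us pass to the limit in $\mathcal D_\varphi$. So $\tilde f$ satisfies \eqref{weak}, first on the countable set and then, by approximation, for all bounded Lipschitz $\varphi$. Its momentum is constant, and its energy does not exceed that of $f_0$.

A loss of energy is excluded as in \cite{MW99}. With $a=\cos^2(\vartheta/2)$, formula \eqref{coll} gives
\[
|v'|^2=a|v|^2+(1-a)|v_*|^2+\omega,\qquad|v_*'|^2=(1-a)|v|^2+a|v_*|^2-\omega,\qquad|\omega|\le\vartheta\,|v\wedge v_*| .
\]
For $\varphi_k=\min(|v|^2,k)$, concavity yields $\Delta\varphi_k\ge-2\vartheta|v\wedge v_*|$. The integral of this lower bound against $B$ is $-C|p|^\gamma|v\wedge v_*|$, whose modulus is at most $C(1+|v|^2)(1+|v_*|^2)$. Since $\Delta\varphi_k\to0$ pointwise, Fatou's lemma in \eqref{weak} shows that the energy of $\tilde f_t$ is at least that of $f_0$.

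Hence $\tilde f$ is a weak solution, and $\tilde f=f$ by uniqueness. This contradicts the choice of the paths. \qed

\subsection{Proof of Theorem \ref{thm:L}}\label{sec:pf2}

A given time is almost surely not a crossing time. By Theorem \ref{thm:cross}, the law of $(x_1(t),v_1(t))$ converges as $\e\to0$ to its law $g^N_t$ in the crossing process. By Proposition \ref{prop:dom}, $g_t^N\le C_0M/\ell$, and now $C_0$ is independent of $N$.

Put $a_R=\int B_R(p,dp')[\varphi(x,v')-\varphi(x,v)]$, and define $a$ in the same way from $B$. Then
\[
\langle g^N_t-g^N_0,\varphi\rangle=\int_0^t\langle g^N_r,v^\parallel\pa_x\varphi\rangle\,dr+\frac1N\sum_{j=2}^N\E\,\Sigma^t_{1j}[a_R].
\]
By Proposition \ref{prop:cs}, $\|a_R-a\|\to0$. Choose $\tilde a$ satisfying the assumptions of Lemma \ref{lem:av}, with $\|a-\tilde a\|$ small. By \eqref{apriori} and that lemma, the last term equals
\[
\int_0^t\E\Big[\frac1N\sum_{j=2}^N\frac\ell\rho\,\one\{x_1-x_j\in(0,\rho)\}\,\tilde a(x_1,v_1,v_j)\Big]dr
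\]
up to an error $C\|a_R-\tilde a\|+C_{\tilde a}(\rho+1/N)$.

Under $\pi_N$, given particle $1$, the summands are independent. So the bracket differs from $\int\tilde a(x_1,v_1,v_*)M(v_*)\,dv_*$ by $O((N\rho)^{-1/2})$ in $L^1(\pi_N)$. By Proposition \ref{prop:dom} the same holds for the process at every time. Let $N\to\infty$, then $\rho\to0$, and then $\tilde a\to a$. We find that $g^N$ satisfies the integrated form of \eqref{lin} up to an error which tends to zero uniformly on $[0,T]$. Together with $g^N_t\le C_0M/\ell$, this gives both the compactness and the equation for the limit points. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}

1. Suppose that $1/\ell$ and $1/(\e R)$ are integers. The periodic extension of our system then solves Newton's equations for exactly $\e^{-2}$ particles in the unit cubic torus. Theorem \ref{thm:NL} thus provides random initial data, in the usual Boltzmann--Grad setting, whose empirical measures converge to $dx\otimes f_t$ for all times. These data are periodic, and so far from independent.

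\medskip
2. Theorem \ref{thm:cross} applies to inhomogeneous data with $\ell$ fixed. It reduces the derivation of the nonlinear equation for $f(t,x,v)$, $x\in\R/\ell\Z$, to a problem about the crossing process alone. Our argument does not solve that problem, because $C_0$ grows exponentially with $N=\ell R^2$. A substitute for \eqref{dom} is needed, in particular for crossings with very small $u$.

\medskip
3. The threshold $\e_0(N,R)$ comes from a compactness argument. To estimate it one would need a quantitative form of Lemma \ref{lem:rigid}, covering the directions in which $\pa_\theta P$ is small but not zero.

\medskip
4. The condition $s>2$ is used in three places: in the convergence of the force, in the factor $\e^{s-2}$ of Lemma \ref{lem:C1}, and in the finiteness of the mean impulse in Proposition \ref{prop:cs}. It includes Maxwell molecules, $s=4$, and all harder inverse power laws. It excludes the Coulomb interaction.

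%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix (on the wave operators)}

We prove Lemma \ref{lem:wave} for $\Omega_+$. The other case follows by time reversal.

For $z>0$ formula \eqref{bar} reads $\bar z=z_*\Psi(z/z_*)$, where $z_*$ is a constant times $|\bar u|^{-2/(s-2)}$ and $\Psi'(\xi)=(1-\xi^{2-s})^{-1/2}$. The case $z<0$ is symmetric. As $\xi\to\infty$ in a sector around the positive axis, $\Psi'\to1$. In a smaller sector $\Psi$ therefore has an analytic inverse which is asymptotic to the identity. Cauchy's estimates give the polynomial bounds on the derivatives of $J^{\pm1}$.

In the barred variables the Hamiltonian is $\bar p^2/2+V$, with $V=2W_1\circ J^{-1}$. By \eqref{W1}, $V$ is analytic and exponentially small in $|{\rm Re}\,\bar z|$ in a region of the following kind: $\bar p$ is near a real vector with nonzero longitudinal component, $|{\rm Re}\,\bar z|$ is large, and $|{\rm Im}\,\bar q|\le c|{\rm Re}\,\bar z|$. For complex $(q,p)$ near a real point with $u\ne0$, the line $(q+\tau p,p)$ lies well inside such a region for $\tau\ge\tau_0$. Consider the equations
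\[
\bar p(\tau)=p+\int_\tau^\infty\pa_{\bar q}V\,d\tau',\qquad
\bar q(\tau)=q+\tau p-\int_\tau^\infty(\bar p-p+\pa_{\bar p}V)\,d\tau' .
\]
For large $\tau_0$ they are solved by iteration, uniquely among exponentially decaying corrections to the line. The iteration converges uniformly, so the solution is analytic in $(q,p)$, and the derivatives of the correction decay exponentially too.

Set $\Omega_+(q,p)=\TT_{-\tau}J^{-1}(\bar q(\tau),\bar p(\tau))$, which is independent of $\tau$. This map is analytic, since the real flow is complete and never reaches a singularity. It is injective because the orbit determines its asymptote. It is symplectic because its composition with a suitable symplectic map tends to the identity in $C^1$; that map is $J\,\TT_\tau$ followed by the free flow over the time $-\tau$. The commutation properties follow from uniqueness.

It remains to describe the range. Along \eqref{2b},
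\[
\dot u=2s\,z\sum_{n\in R\Z^2}|q+n|^{-s-2}.
\]
So $zu$ is strictly increasing outside the invariant set $\{z=u=0\}$. If $zu>0$ at some time, then $|z|$ grows at least linearly from then on. The barred variables then approach a free line exponentially fast, and the orbit belongs to the range of $\Omega_+$. The converse is clear, and the condition is open.

Consider finally the points for which $zu\le0$ at all later times, with $|z|$ and the energy below a given bound. They form a forward invariant set, of finite volume modulo $R\Z^2$. Outside $\{z=u=0\}$ it contains no recurrent point. By Poincar\'e's theorem it is a null set. \qed

\end{document}
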